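# An Ax–Katz theorem for algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be a smooth complete intersection over any field, with Ax–Katz exponent $\kappa$. Paranjape's conjecture predicts that degree-zero cycles on $X$ of dimension or codimension less than $\kappa$ are torsion. Except for intersections of quadrics, this is known in general only in a much smaller range. We prove the codimension statement up to divisible groups, for every multidegree and in the whole predicted range. For all primes $\ell$ above an explicit bound, $X$ and $\mathbb P^n$ have the same mod $\ell$ motivic cohomology in weights less than $\kappa$. In characteristic $p$ we show that the graph of Frobenius satisfies Ax–Katz divisibility as an algebraic cycle.

## 1. Introduction

Let $k$ be a field, and let
$$X=\{f_1=\dots=f_r=0\}\subset\mathbb P^n_k$$
be a smooth complete intersection of dimension $D=n-r$, with hyperplane class $h$. Put
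$$d_i=\deg f_i,\qquad d=\max d_i,\qquad I=n+1-\sum_i d_i,\qquad \kappa=\lceil I/d\rceil .$$
We assume $d\ge2$ and $I>0$. An integer $c$ satisfies $c<\kappa$ exactly when $cd<I$.

Over $\mathbb F_q$, the theorem of Ax and Katz [Ax, Ka] gives $\#X(\mathbb F_q)\equiv\#\mathbb P^n(\mathbb F_q)$ modulo $q^\kappa$. The Bloch–Beilinson philosophy predicts a counterpart for cycles. Let $A_i(X)=A^{D-i}(X)$ be the group of degree-zero classes in $CH_i(X)$, modulo torsion.

**Conjecture** ([Pa, Conj. 1.8]; [BT, Conj. 1.1]). *$A_i(X)=0$ for $i<\kappa$.*

By decomposition of the diagonal [BS, Pa], the conjecture also predicts that $A^c(X)=0$ for $c<\kappa$. This second statement is part of Hartshorne's weak Lefschetz conjecture for Chow groups [Ha].

### Previous results

The case $i=0$ is due to Roitman [Ro]. The cases $c\le2$ follow from the Grothendieck–Lefschetz theorem and from Bloch–Srinivas [BS]. Otwinowska [Ot] proved the conjecture for intersections of quadrics. Bernardara and Tabuada [BT] gave a categorical proof for two quadrics and for three odd-dimensional quadrics.

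For $d\ge3$, Esnault, Levine and Viehweg [ELV] proved $A_i(X)=0$ when
$$\sum_j\binom{d_j+i}{i+1}\le n .$$
Otwinowska [Ot] and Hirschowitz–Iyer [HI] improved this bound. Voisin [Voi] deduced the conjecture for very general $X$ from a strong form of the generalized Hodge conjecture.

The unconditional results for $d\ge 3$ use linear subspaces of $X$. For hypersurfaces of fixed degree they therefore reach only $i=O(n^{1/(d-1)})$, whereas $\kappa\approx n/d$. To my knowledge, the known results in codimension $c\ge3$, with rational or finite coefficients, are deduced from these and have the same limitation.

### New results

The following theorems hold for every $X$ as above, with no genericity assumption.

**Theorem 1.** *For every field $k$ and every $c<\kappa$, the group $A^c(X)$ is divisible.*

Call a prime $\ell$ *good for $c$* if
$$c(\ell-1)<I\left\lfloor\frac{\ell-1}{d}\right\rfloor .\tag{1}$$
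Suppose $0\le c<\kappa$, so that $I\ge cd+1$. Then every prime $\ell\equiv1\pmod d$ is good. Since $\lfloor(\ell-1)/d\rfloor\ge(\ell-d)/d$, every prime $\ell>d+cd(d-1)$ is also good. For $c\ge1$ this includes all primes $\ell>cd^2$.

**Theorem 2.** *Let $0\le c<\kappa$, and let $\ell\ne\operatorname{char}k$ be good for $c$. Then the restriction map in motivic cohomology*
$$H^j(\mathbb P^n,\mathbb Z/\ell(c))\longrightarrow H^j(X,\mathbb Z/\ell(c))$$
*is an isomorphism for all $j$. In particular, $CH^c(X)$ has no $\ell$-torsion, and*
$$CH^c(X)/\ell=(\mathbb Z/\ell)\,h^c .$$

This does not follow from the Lefschetz theorem in étale cohomology. Chow groups modulo $\ell$ can be infinite even over $\mathbb C$ [To].

In characteristic $p$ we also reach cycles of small dimension. For $q=p^s$, let $F_q:X\to X^{(q)}$ be the relative Frobenius. Say that $F_q$ is *divisible by $p^a$* if its graph can be written in $CH^D(X^{(q)}\times X)_{\mathbb Q}$ as
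$$p^a\cdot(\text{an integral cycle})+(\text{a rational polynomial in the two hyperplane classes}).$$

**Theorem 3.** *Suppose $\operatorname{char}k=p>0$.*

1. *There is a constant $b$, depending only on $p$, $n$ and the $d_i$, such that $F_{p^s}$ is divisible by $p^a$ whenever $0\le a\le sI/d-b$.*
2. *If $p>D$ and $p$ is good for $\kappa-1$, then $F_p$ is divisible by $p^\kappa$.*
3. *If $k$ is perfect, then $A_i(X)$ is $p$-divisible for every $i<\kappa$.*

**Corollary 4.** *If $K_0(X)$ is finitely generated, then $A^c(X)=0$ for $c<\kappa$. If moreover $k$ is finite, then $A_i(X)=0$ for $i<\kappa$.*

*Proof.* These groups embed in components of the finitely generated group $\operatorname{ch}(K_0(X))$. A finitely generated torsion-free group that is divisible by some prime is zero. ∎

Bass's conjecture predicts that $K_0(X)$ is finitely generated whenever $k$ is finitely generated. It therefore implies the codimension statement over every field, and Paranjape's conjecture itself over $\overline{\mathbb F}_p$.

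We do not prove the conjecture with rational coefficients. What remains in codimension less than $\kappa$ is to exclude a $\mathbb Q$-vector space of cycles. As a bound for all multidegrees, the range of our theorems is sharp: a split quadric of even dimension has $A^\kappa=A_\kappa\cong\mathbb Z$.

### Method

Consider polynomial curves $x(t)$ of degree $e\approx m/d$ on the cone over $X$. Evaluating them at $0$ and at the $m$-th roots of unity gives a $\mu_m$-equivariant correspondence from $X^m$ to $X$. We apply it to the $m$-th external power of a cycle of codimension $c$, and compute the result by localization.

The power operation contributes a zero of order about $cm$. The space of curves contributes a pole of order about $Im/d$. The result must be integral, so for $c<I/d$ the cycle must be divisible.

The class $J$ below is a coefficient of Givental's hypergeometric series, and the spaces of polynomial curves are the ones he uses [Gi]. Evaluation at roots of unity is the idea behind the quantum Steenrod operations of Fukaya and Seidel–Wilkins [SW]. The power operations are those of Atiyah [At], Voevodsky [Voe] and Brosnan [Br].

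## 2. An equivariant correspondence

Fix an integer $m>d$. Put $G=\mu_m$ and $e=\lfloor(m-1)/d\rfloor$, so that $e\geq1$ and $de<m$. Let $\chi$ be the standard character of $G$, and let $\zeta\in\mathbb C$ be a primitive $m$-th root of unity.

### Two theories

For a quasi-projective $G$-scheme $W$, let $\mathsf T(W)$ denote either of the following groups.

* **K-theory.** $\mathsf T(W)$ is the Grothendieck group of equivariant coherent sheaves. Its localization is $\mathsf T(W)_{\rm loc}=\mathsf T(W)\otimes_{R(G)}\mathbb Q(\zeta)$, where $\chi\mapsto\zeta$. The Euler class of a bundle is $\operatorname{eu}(E)=\sum_i(-1)^i[\Lambda^iE^\vee]$.
* **Chow theory**, used only when $m=\ell$ is a prime invertible in $k$. Here $\mathsf T(W)=CH^G_*(W)/\ell$, as in [EG]. Its localization is $\mathsf T(W)_{\rm loc}=\mathsf T(W)[u^{-1}]$, where $u=c_1(\chi)$. The Euler class is the top Chern class.

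Both theories have proper push-forward and a right exact localization sequence. They also have the following standard properties.

**(T1)** If $W$ has no fixed points, then $\mathsf T(W)_{\rm loc}=0$.

**(T2)** If $W$ is smooth, with fixed components $j_a:\Phi_a\hookrightarrow W$ and normal bundles $N_a$, then $[W]=\sum_a j_{a*}\bigl(\operatorname{eu}(N_a)^{-1}\bigr)$ in $\mathsf T(W)_{\rm loc}$.

**(T3)** An invariant section $\sigma$ of an equivariant bundle $E$, with zero scheme $Z$, defines a map $\sigma^!:\mathsf T(W)\to\mathsf T(Z)$. This map commutes with proper push-forward and with Euler classes. If $E=E'\oplus E''$ and $\sigma$ is a regular section of $E'$, then $\sigma^![W]=\operatorname{eu}(E'')[Z]$.

In K-theory, (T1) and (T2) are Thomason's localization theorem [Th]. It holds for diagonalizable group schemes in any characteristic. In Chow theory, (T1) holds because the action is then free, so $u$ is nilpotent. Property (T2) follows from (T1) and the self-intersection formula. The map in (T3) is given by the Koszul complex, or by the localized top Chern class [Fu, §14.1].

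### Two targets

We use a smooth projective $G$-variety $Y$ and an equivariant map $\phi:X\to Y$, where $G$ acts trivially on $X$. There are two cases.

**(a)** The integer $m$ is invertible in $k$. Then $Y=\operatorname{Map}(\mu_m,X)$ with the translation action, and $\phi$ is the diagonal. If $k$ contains the $m$-th roots of unity, then $Y=X^m$ with the cyclic action. In general $Y$ is a Weil restriction, and the constructions below descend from $k(\mu_m)$.

**(b)** The integer $m=q$ is a power of $\operatorname{char}k$. Then $Y=X^{(q)}$ with the trivial action, and $\phi=F_q$.

Define
$$J=\frac{\prod_{i=1}^r\prod_{j=1}^{d_ie}\operatorname{eu}\bigl(\mathcal O_X(d_i)\otimes\chi^j\bigr)}{\prod_{j=1}^{e}\operatorname{eu}\bigl(\mathcal O_X(1)\otimes\chi^j\bigr)^{n+1}}\ \in\ \mathsf T(X)_{\rm loc}.$$

**Proposition 5.** *There is a class $\Gamma\in\mathsf T(Y\times X)$ whose image in $\mathsf T(Y\times X)_{\rm loc}$ is*
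$$(\phi,\mathrm{id})_*J+(\phi\times\mathrm{id})_*C,\tag{2}$$
*where $C\in\mathsf T(X\times X)_{\rm loc}$ is the restriction of a class on $\mathbb P^n\times\mathbb P^n$.*

The point is that $\Gamma$ exists before localization.

*Proof.* **Step 1: the space of curves.** Let $V=k^{n+1}$, and consider the projective bundle of lines
$$R=\mathbb P_X\bigl(\mathcal O_X(-1)\oplus Vt\oplus\dots\oplus Vt^e\bigr),\qquad \mathcal H=\mathcal O_R(1).$$
A point of $R$ consists of a point $L\in X$, viewed as a line in $V$, and a nonzero polynomial
$$x(t)=w_0+w_1t+\dots+w_et^e,\qquad w_0\in L,$$
taken up to scalars. The group $G$ acts by rescaling $t$, so that $t^j$ has weight $\chi^j$.

The polynomial $f_i(x(t))$ has degree at most $d_ie$, and its constant term is $f_i(w_0)=0$. The remaining coefficients form an invariant section $\sigma$ of
$$E=\bigoplus_{i=1}^r\ \bigoplus_{j=1}^{d_ie}\mathcal H^{d_i}\otimes\chi^j .$$
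Let $Z\subset R$ be its zero scheme. On $Z$, every polynomial $f_i(x(t))$ vanishes identically. We make no assumption on the dimension or the singularities of $Z$.

**Step 2: the fixed loci.** The characters $\chi^0,\dots,\chi^e$ are distinct. So the fixed components of $R$ are the loci $\Phi_a$ where $x(t)=wt^a$, for $0\le a\le e$. Put $Z_a=Z\cap\Phi_a$. By (T2) and (T3), the localized class $\sigma^![R]$ is the sum of the push-forwards of the classes
$$\gamma_a=\sigma^!\bigl(\operatorname{eu}(N_a)^{-1}\bigr)\in\mathsf T(Z_a)_{\rm loc}.$$

On $\Phi_0=X$, the section $\sigma$ vanishes, $\mathcal H=\mathcal O_X(1)$, and
$$N_0=\bigoplus_{j=1}^e\bigl(\mathcal O_X(1)\otimes\chi^j\bigr)^{\oplus(n+1)}.$$
Hence $Z_0=X$ and $\gamma_0=J$.

For $a\ge1$ we have $\Phi_a=\mathbb P^n\times X$, with points $([w],L)$. On this component $\mathcal H=\mathcal O(1,0)\otimes\chi^{-a}$ and $f_i(x(t))=f_i(w)t^{ad_i}$. Thus $\sigma$ is a regular section of the direct summand
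$$\bigoplus_i\mathcal H^{d_i}\otimes\chi^{ad_i}=\bigoplus_i\mathcal O(d_i,0),$$
and $Z_a=X\times X$. The complementary summand of $E$ and the bundle $N_a$ are both sums of equivariant line bundles restricted from $\mathbb P^n\times\mathbb P^n$. By (T3), $\gamma_a$ is restricted from $\mathbb P^n\times\mathbb P^n$. Put $C=\sum_{a\ge1}\gamma_a$.

**Step 3: evaluation.** Let $Z^\circ\subset Z$ be the invariant open set on which $x(z)\ne0$ for all $z\in\mu_m(\bar k)$. It contains every $Z_a$. Define a closed subscheme $\overline Z\subset Z\times Y$ as follows.

In case (a), impose $x(z)\in y(z)$ for all $z\in\mu_m$, where $y\in Y$.

In case (b), impose $x(1)^{[q]}\in y$, where $[q]$ raises each coordinate to the $q$-th power. The vector $x(1)^{[q]}=\sum_a w_a^{[q]}$ is invariant under $\mu_q$.

In both cases $\overline Z$ is invariant and projective. Since $f_i(x(t))=0$ on $Z$, the projection $\overline Z\to Z$ is an isomorphism over $Z^\circ$. The boundary $\overline Z\setminus Z^\circ$ has no fixed points. The map
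$$\pi:\overline Z\to Y\times X,\qquad (L,x,y)\mapsto(y,L)$$
restricts to $(\phi,\mathrm{id})$ on $Z_0$, and to $\phi\times\mathrm{id}$ on $Z_a$ for $a\ge1$.

Choose any $\gamma\in\mathsf T(\overline Z)$ extending $\sigma^![R]|_{Z^\circ}$. By (T1) and the localization sequence, the restriction $\mathsf T(\overline Z)_{\rm loc}\to\mathsf T(Z^\circ)_{\rm loc}$ is injective. So, after localization, $\gamma$ is the sum of the push-forwards of the $\gamma_a$. The class $\Gamma=\pi_*\gamma$ therefore satisfies (2). ∎

Now let $\xi$ be an equivariant class on $Y$, either in K-theory or in mod $\ell$ motivic cohomology. Put $\Gamma_*\xi=\operatorname{pr}_{X*}(\Gamma\cdot\operatorname{pr}_Y^*\xi)$. After localization, the projection formula gives
$$\Gamma_*\xi=J\cdot\phi^*\xi+\operatorname{pr}_{2*}\bigl(C\cdot\operatorname{pr}_1^*\phi^*\xi\bigr).$$
The class $C$ is a sum of external products of classes restricted from $\mathbb P^n$. Therefore
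$$\boxed{\ \Gamma_*\xi\equiv J\cdot\phi^*\xi\quad\text{modulo localized classes restricted from }\mathbb P^n.\ }\tag{3}$$

## 3. Proof of Theorem 2

Write $H^{j,c}(W)=H^j(W,\mathbb Z/\ell(c))$, and let $H(W)$ be the direct sum over all bidegrees. Condition (1) forces $\ell>d$, so $\ell$ is odd and prime to $\deg X$.

**Injectivity.** Restriction to $X$ followed by push-forward to $\mathbb P^n$ is multiplication by $(\deg X)h^r$. Since $c<I\le D$, we have $c+r\le n$. By the projective bundle formula, this multiplication is injective in weight $c$.

**Power operations.** To prove surjectivity we may assume that $k$ is perfect and contains the $\ell$-th roots of unity. Indeed, the perfect closure of $k(\mu_\ell)$ is a union of finite extensions of degree prime to $\ell$, and surjectivity descends by transfer.

Take $m=\ell$ in case (a). We use two facts from [Voe].

**(V1)** For the trivial action on $X$,
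$$H_G(X)=H(X)[u]\oplus v\,H(X)[u],$$
where $v$ has bidegree $(1,1)$. See [Voe, §6], where the letters $u$ and $v$ are interchanged.

**(V2)** For $\alpha\in H^{j,c}(X)$ there is a class $P(\alpha)\in H_G(X^\ell)$ such that
$$\phi^*P(\alpha)\equiv\sum_{i=0}^cP^i(\alpha)\,(-u^{\ell-1})^{c-i}\pmod{v\,H(X)[u]}.$$
Here the $P^i$ are the reduced power operations, and $P^0=\mathrm{id}$. See [Voe, §§5 and 9], and also [Br] for Chow groups.

We need the class $P(\alpha)$ itself, and not only its restriction to the diagonal, so we recall its construction. Let $W'\to W$ be a $G$-torsor of smooth varieties. Take a mod $\ell$ cycle on $W'\times\mathbb A^c$ that is equidimensional of relative dimension zero over $W'$. The fibre product over $W'$ of its $\ell$ conjugates is invariant. It descends to a cycle of the same kind on a vector bundle of rank $\ell c$ over $W$.

This construction preserves zero and commutes with base change. Such cycles represent motivic cohomology, so it defines a pointed map of motivic cohomology spaces. On $\pi_s$ it gives a norm map
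$$H^{2c-s,c}(W')\to H^{2\ell c-s,\ell c}(W);$$
see [Voe, §5] and [BH, §14].

We may assume $s=2c-j\ge0$, since otherwise $H^{j,c}(X)=0$. Let $U/G$ be an approximation to $BG$. Then $P(\alpha)$ is the norm of $\operatorname{pr}_1^*\alpha$ along $X^\ell\times U\to(X^\ell\times U)/G$. By base change, $\phi^*P(\alpha)$ is Voevodsky's total power of $\alpha\in\widetilde H^{2c,c}(S^s\wedge X_+)$. Its expansion is the one stated in (V2).

**Surjectivity.** In Chow theory,
$$J=\frac{\prod_i\prod_{j=1}^{d_ie}(d_ih+ju)}{\prod_{j=1}^e(h+ju)^{n+1}}=\lambda\,u^{-eI}+(\text{terms with lower powers of }u),$$
where
$$\lambda=\frac{\prod_i(d_ie)!}{(e!)^{n+1}}.$$
Since $de<\ell$, the element $\lambda\in\mathbb F_\ell$ is nonzero.

Let $\overline H$ be the cokernel of $H(\mathbb P^n)\to H(X)$. It is a module over $\mathbb F_\ell[h]$. Apply (3) to $\xi=P(\alpha)$ and take the component not involving $v$. This gives an identity in $\overline H[u,u^{-1}]$.

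By (V1), the left side contains no negative power of $u$. By (V2), the term of highest possible degree in $u$ on the right side is
$$(-1)^c\lambda\,\overline\alpha\;u^{c(\ell-1)-eI}.$$
The exponent is negative by (1). Hence $\overline\alpha=0$, which proves surjectivity.

Taking $j=2c$ gives $CH^c(X)/\ell=(\mathbb Z/\ell)h^c$. The $\ell$-torsion of $CH^c(X)$ is the image of $H^{2c-1,c}(X)$ under the Bockstein map. By surjectivity it comes from the $\ell$-torsion of $CH^c(\mathbb P^n)$, which is zero. ∎

## 4. Proof of Theorem 1

To treat all primes, including the characteristic, we use K-theory. Fix any prime $\ell$ and let $m=\ell^s>d$. Let $\nu$ be the valuation of $\mathbb Q(\zeta)$ with $\nu(\ell)=1$. The rank of the K-theory class $J$ is
$$\theta_m=\frac{\prod_i\prod_{j=1}^{d_ie}(1-\zeta^{-j})}{\prod_{j=1}^e(1-\zeta^{-j})^{n+1}}.$$

**Lemma 6.** *As $s\to\infty$, we have $\nu(\theta_m)=-sI/d+O(1)$. For $s=1$, we have $\nu(\theta_\ell)=-eI/(\ell-1)$.*

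*Proof.* Let $\varphi$ be Euler's function. For $0<j<m$ we have $\nu(1-\zeta^{-j})=\ell^{\nu(j)}/\varphi(m)$. This gives the case $s=1$.

In general, $\ell^{\nu(j)}=\sum_{\ell^i\mid j}\varphi(\ell^i)$. So for $0\le B<m$,
$$\sum_{j=1}^B\nu(1-\zeta^{-j})=\frac1{\varphi(m)}\sum_{i=0}^{s-1}\varphi(\ell^i)\left\lfloor\frac B{\ell^i}\right\rfloor .$$
Removing the floors changes the right side by at most $1/(\ell-1)$, and turns it into $\frac Bm\bigl(s+\frac1{\ell-1}\bigr)$. The sum is therefore $sB/m+O(1)$.

It follows that $\nu(\theta_m)=-seI/m+O(1)$. Finally, $|e/m-1/d|\le1/m$. ∎

**Lemma 7.** *Let $\Lambda$ be a subgroup of a $\mathbb Q$-vector space. Let $w\in\Lambda$ and $\theta\in\mathbb Q(\zeta)$ satisfy $w\otimes\theta\in\Lambda\otimes\mathbb Z[\zeta]$. If $a\ge0$ is an integer with $\nu(\theta)<1-a$, then $w\in\ell^a\Lambda$.*

*Proof.* Expand $\theta$ in a $\mathbb Z$-basis of $\mathbb Z[\zeta]$. Each coordinate lies in the group $\{y\in\mathbb Q:yw\in\Lambda\}$, which contains $\mathbb Z$. Some coordinate has valuation at most $\nu(\theta)$, hence at most $-a$. So this group contains $\ell^{-a}$. ∎

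Let $\Lambda^c(X)=\Lambda_{D-c}(X)$ be the image of $CH^c(X)$ in $CH^c(X)_{\mathbb Q}/\mathbb Qh^c$.

**Lemma 8.** *If $\Lambda^c(X)$ is $\ell$-divisible, then so is $A^c(X)$.*

*Proof.* The group $A^c(X)$ embeds in $\Lambda^c(X)$, and the degree map shows that the quotient has order dividing $\deg X$. This finite quotient is $\ell$-divisible, so it has no $\ell$-torsion. Hence if $x\in A^c(X)$ equals $\ell y$ with $y\in\Lambda^c(X)$, then $y\in A^c(X)$. ∎

*Proof of Theorem 1.* Let $\mathcal E$ be a vector bundle on $X$. We first find an equivariant bundle $\xi$ on $Y$ such that $\phi^*\xi$ becomes the Adams operation $\psi^m[\mathcal E]$ under $\chi\mapsto\zeta$.

If $\ell=\operatorname{char}k$, use case (b) and take $\xi=\mathcal E^{(m)}$. Frobenius pull-back equals $\psi^m$, by the splitting principle.

Otherwise, use case (a) and take $\xi=\mathcal E^{\boxtimes m}$ with the cyclic action, as in [At]. By the splitting principle we may assume that $\mathcal E$ is a sum of line bundles $L_i$. Then $\mathcal E^{\otimes m}$ is a sum indexed by words of length $m$. Each orbit of nonconstant words contributes a multiple of a permutation representation that does not contain a faithful-order obstruction to cancellation: its class is $\sum_{a=0}^{g-1}\chi^{am/g}$, where $g>1$ is the size of the orbit. This class maps to $0$ under $\chi\mapsto\zeta$. The constant words contribute $\sum_iL_i^m=\psi^m[\mathcal E]$.

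In both cases, $\Gamma_*\xi$ lies in $K_0(X)\otimes R(G)$. By (3) and the additivity of $\psi^m$, every $x\in K_0(X)$ satisfies
$$J\cdot\psi^m(x)\in\operatorname{im}\bigl(K_0(X)\otimes\mathbb Z[\zeta]\bigr)+\operatorname{im}\bigl(K_0(\mathbb P^n)\otimes\mathbb Q(\zeta)\bigr).\tag{4}$$

Let $\alpha=\sum n_W[W]\in CH^c(X)$, and put $x=\sum n_W[\mathcal O_W]$. The lowest term of $\operatorname{ch}(x)$ is $\alpha$, in codimension $c$. Therefore
$$\operatorname{ch}_c\bigl(J\cdot\psi^m(x)\bigr)=\theta_m\,m^c\,\alpha .$$
The class $c!\operatorname{ch}_c$ is integral on $K_0(X)$. So (4) gives
$$\overline\alpha\otimes c!\,m^c\theta_m\in\Lambda^c(X)\otimes\mathbb Z[\zeta].$$

By Lemma 6,
$$\nu(c!\,m^c\theta_m)=s(c-I/d)+O(1).$$
This is negative for large $s$, because $c<I/d$. Lemma 7 then gives $\overline\alpha\in\ell\Lambda^c(X)$. By Lemma 8, $A^c(X)$ is $\ell$-divisible. The prime $\ell$ was arbitrary. ∎

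## 5. Proof of Theorem 3

Use K-theory in case (b), with $\ell=p$ and $m=q=p^s>d$. Let $\Lambda$ be the image of $CH^D(X^{(q)}\times X)$ in the quotient of $CH^D(X^{(q)}\times X)_{\mathbb Q}$ by the polynomials in the two hyperplane classes. Let $g_q\in\Lambda$ be the class of the graph of $F_q$. We apply $\operatorname{ch}_D$ to the two terms of (2).

The map $(F_q,\mathrm{id})$ is a closed immersion of codimension $D$. By Grothendieck–Riemann–Roch, the first term gives $\theta_q$ times the class of the graph.

The second term gives a polynomial in the hyperplane classes. This again follows from Grothendieck–Riemann–Roch, because the Todd classes of $X$ and $X^{(q)}$ are polynomials in $h$, and $F_{q*}h^a=q^{D-a}h^a$.

Since $\Gamma$ is an integral class and $D!\operatorname{ch}_D$ is integral, we obtain
$$g_q\otimes D!\,\theta_q\in\Lambda\otimes\mathbb Z[\zeta].\tag{5}$$

**Part 1** follows from (5) and Lemmas 6 and 7. We enlarge $b$ to cover the finitely many $q\le d$.

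**Part 2.** Since $p$ is good for $\kappa-1$, we have $p>d$. Since also $p>D$,
$$\nu(D!\,\theta_p)=-\frac{eI}{p-1}<1-\kappa .$$
Now apply Lemma 7 to (5) with $a=\kappa$.

**Part 3.** Because $k$ is perfect, base change $\alpha\mapsto\alpha^{(q)}$ is an isomorphism $\Lambda_i(X)\cong\Lambda_i(X^{(q)})$. The relative Frobenius of an $i$-dimensional variety has degree $q^i$. Hence
$$F_{q*}\alpha=q^i\alpha^{(q)}\qquad\text{for }\alpha\in CH_i(X).$$

A polynomial in the hyperplane classes, viewed as a correspondence, sends every $i$-cycle into $\mathbb Qh^{D-i}$. So Part 1 gives
$$p^{si}\Lambda_i(X)\subset p^a\Lambda_i(X)\qquad\text{for }0\le a\le sI/d-b .$$
Since $i<I/d$, we may take $a=si+1$ once $s$ is large. The group $\Lambda_i(X)$ is torsion-free, so it is $p$-divisible. Lemma 8 completes the proof. ∎
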